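# Molecules condense while atoms do not: Bose ground states without a p = 0 condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge2$ we give an explicit finite-range two-body potential for identical bosons in three dimensions with the following ground state. In the thermodynamic limit, over an interval of densities, groups of $q$ atoms condense at zero total momentum, while the density matrices of all lower orders decay exponentially. In particular, the number of atoms with $p=0$ stays bounded. For $q=2$ this is pair condensation without atomic condensation. For $q=4$ the force can be taken central.

## 1. Introduction

Penrose and Onsager [1] identified Bose–Einstein condensation with a macroscopic eigenvalue of the one-particle density matrix. Yang [2] allowed off-diagonal long-range order to appear first in a density matrix of higher order. For bosons this leaves two possibilities, among others.

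**Atomic ground state:** a positive fraction of the atoms has $p=0$.

**Molecular ground state of order $q$:** groups of $q$ atoms condense at total momentum zero, and smaller groups have no long-range order.

Jain [3] argued that a central two-body force always gives a condensate of pairs and never one of atoms. This is false in general: recent preprints of OpenAI [4] prove that dilute hard spheres, and dilute gases with bounded repulsive radial potentials of finite range, have an atomic ground state in the thermodynamic limit. The question remains whether two-body forces can produce a molecular ground state at all.

Boson pairing goes back to Valatin and Butler and to Nozières and Saint James [5]. A molecular phase is predicted by mean-field and field-theoretic treatments of resonant gases [6]. The rigorous or exact results known to us concern truncated mean-field Hamiltonians [7] or special lattice models [8]. We know of no proof for identical bosons in three-dimensional space with a fixed local pair potential. We give one here, for every $q$.

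Let $D=\{je_3: j\in\mathbb Z,\ 1\le|j|\le q-1\}$ (the *chain case*), or let $q=4$ and let $D$ be the unit sphere (the *central case*). For integers $1/a$ and $M$ put
$$b=qa,\qquad \lambda=(\log 1/a)^8,\qquad d(x)=\operatorname{dist}(x/a,D).$$
The potential consists of a hard core, a well, a finite barrier and a weak tail:
$$V=V_0+\frac1M\mathbf 1_{|x|\le1/8},\qquad
V_0(x)=\begin{cases}+\infty,&|x|\le a/2,\\ -\lambda a^{-2},&d(x)<0.01,\\ (5q)^3\lambda a^{-2},&\text{elsewhere in }|x|\le5b,\\ 0,&|x|>5b.\end{cases}\tag{1}$$
On the torus of integer side $L$ let
$$H_N=-\sum_i\Delta_i+\sum_{i<j}V(x_i-x_j).$$
Its lowest eigenvalue $E_N$ is the same with or without Bose symmetry. For a normalized bosonic ground state $\Psi$ put $\gamma_k=\binom Nk\operatorname{Tr}_{N-k}|\Psi\rangle\langle\Psi|$. Points of $(\mathbb Z/L\mathbb Z)^3$ are called *sites*, and $B_v$ is the unit cube centred at the site $v$.

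**Theorem.** *In either case one can fix $A,M,a$ and positive constants $c_*,C_*$ so that the following holds for all large $L$ and all multiples $N$ of $q$ with $AM\le N/L^3\le2AM$.*

*(I) For every ground state, every $1\le k<q$ and all sites $u,v$,*
$$\|\mathbf 1_{B_u^k}\,\gamma_k\,\mathbf 1_{B_v^k}\|\le C_*e^{-|u-v|}.$$
*In particular, the occupation of every one-particle state is bounded independently of $N$.*

*(II) For every nonnegative ground state,*
$$\langle f_0,\gamma_qf_0\rangle\ge c_*N,$$
*where $f_0$ is the normalized indicator of $\{\operatorname{diam}(x_1,\dots,x_q)\le2\}$, a state of total momentum zero.*

Both statements also hold for the zero-temperature Gibbs state (Section 3).

Part (I) is proved in Sections 2.1–2.4 by a space-time Peierls argument, in the tradition of Ginibre [9], for a charge conserved modulo $q$.

Part (II) is proved in Sections 2.5–2.9 and follows the strategy of [4]. Normalized insertion, joint bounds on deficient cells, resampling of bridges, and a second moment over random routes with detours all appear there, building on [10, 11]. The theorems of [4] do not apply here, because the objects that condense have internal motion and can dissociate. The additional ingredients are the control of these two effects and an exact reduction to independent binary switches.

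## 2. Dynamics of $q$ particles and the ground state of the gas

Parameters are fixed in the order $A,\ell,m,M,a$, where $\ell$ and $m$ are introduced in Section 2.6. Constants $c,C$ depend only on $q$, and on $A$ and $\ell$ once these are fixed. Constants $C_a$ may depend on everything except $L$ and $N$. The symbol $o(1)$ refers to $a\to0$, uniformly in $L$ and $N$.

### 2.1. A molecule repels other atoms and forgets its shape

**(a).** *At most $q$ points can satisfy $d(x_i-x_j)\le0.05$ pairwise.* Take $a=1$. In the chain case, round $x_i-x_1$ to $n_ie_3$. The integers $n_i$ are distinct and differ by at most $q-1$.

In the central case write $|x_i-x_j|^2=1+\epsilon_{ij}$ with $|\epsilon_{ij}|<0.11$. For at most five points and real $c_i$ with sum zero,
$$2\Big|\sum c_ix_i\Big|^2=\sum c_i^2-\sum_{i\ne j}c_ic_j\epsilon_{ij}\ge0.56\sum c_i^2 .$$
Five such points would be affinely independent, which is impossible. The same positivity shows that any six lengths in $[0.95,1.05]$ are the edges of a nondegenerate tetrahedron.

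A *molecule* is a set of $q$ atoms with $d(x_i-x_j)<0.05$ pairwise. We order its atoms along $e_3$ in the chain case, and with positive orientation in the central case. It has a centre of mass $R$ and a shape $\zeta=((x_i-R)/a)_i$.

The set $\Omega$ of shapes is a bounded connected Lipschitz domain. Indeed, it is convex in the chain case, and in the central case its closure is diffeomorphic to a closed cube times $SO(3)$. The same holds for the subset $\Omega_0$ defined with $0.01$ in place of $0.05$.

**(b).** For every molecule $\alpha$ and every point $y$,
$$\sum_{i\in\alpha}V_0(x_i-y)\ge0.\tag{2}$$
If one term is negative, then $y$ is within $2b$ of every atom of $\alpha$. By (a), another term is then at least $(5q)^3\lambda a^{-2}$.

**(c).** Let $h=-\Delta_R/q+h_{\rm int}$ be the $q$-atom Hamiltonian with Dirichlet conditions on $\partial\Omega$. Let $\varepsilon_0$ and $\varphi$ be the ground energy and positive normalized ground state of $h_{\rm int}$. We have
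$$a^2h_{\rm int}=-\Delta_\zeta+\lambda W+\tbinom q2(a^2/M-\lambda),$$
where $W=0$ on $\Omega_0$ and $1\le W\le C$ elsewhere. By monotone convergence of forms and compactness, the eigenvalues of $-\Delta+\lambda W$ increase to the Dirichlet eigenvalues of $\Omega_0$. Hence $a^2h_{\rm int}$ has a gap at least $c$, and
$$\varepsilon_0=-\tbinom q2\lambda a^{-2}+O(a^{-2}).$$

On a bounded Lipschitz domain, the Dirichlet heat kernel at time 1 is bounded above and below by multiples of $\phi\otimes\phi$, where $\phi$ is the first eigenfunction [12]. The kernel $k_t$ of $\exp(-ta^2(h_{\rm int}-\varepsilon_0))$ therefore satisfies
$$e^{-C\lambda}\phi\otimes\phi\le k_1\le C\phi\otimes\phi.$$
Since $k_1\varphi=\varphi$, this gives $\langle\phi,\varphi\rangle\ge c$, then $\varphi\ge e^{-C\lambda}\phi$, and so $k_1(\zeta,\zeta)\le e^{C\lambda}\varphi(\zeta)^2$. The eigenfunction expansion and the Cauchy–Schwarz inequality yield
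$$\Big|\frac{k_t(\zeta,\zeta')}{\varphi(\zeta)\varphi(\zeta')}-1\Big|\le e^{C\lambda-c(t-1)}=o(1)\qquad(t\ge a^{-2}).\tag{3}$$

### 2.2. Dissociation is improbable

**(a).** Put $\mu=\varepsilon_0/q+A$, so that $\mu=-\frac{q-1}2\lambda a^{-2}(1+o(1))$. Call $N$ *stable* if
$$E_n-\mu n\ge E_N-\mu N\qquad(0\le n\le N).$$
In Sections 2.2 and 2.3 we assume that $N$ is stable, and we put $K=H_N-E_N$. Write $T_t[G]$ for the Feynman–Kac operator $e^{-tK}$ with a nonnegative path functional, or an event, $G$ inserted.

For a set $I$ of labels let $U_I$ be the sum of $V$ over the pairs that meet $I$. Then
$$K=(-\Delta_I+U_I-\mu|I|)+(H_{N-|I|}-E_N+\mu|I|),\tag{4}$$
and the second bracket is nonnegative. Suppose $G\exp(-\int(U_I-\mu|I|)\,dt)$ is bounded by a functional of the paths in $I$ alone. Then the kernel of $T_t[G]$ is at most the free kernel of that functional times the kernel of a contraction. We call this *removing* $I$.

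Divide the torus into *cubelets* of side $a/4$. Each holds at most one atom. If the initial and final cubelets of the removed atoms are prescribed, the sum over their labels costs nothing in norm. Different labels give operators with orthogonal initial spaces and orthogonal final spaces.

**(b).** Two atoms are *bonded* if $d(x_i-x_j)<0.03$. An atom is *regular* if the atoms within $4b$ of it, itself included, are exactly $q$ mutually bonded atoms. These form its *group*, which is more than $3b$ from all other atoms.

Divide time into closed *slabs* of length $\tau=a^2\lambda^{-3/4}$. An atom is *fast* in a slab if its path there has diameter above $a/1000$. A fast atom *hits* the cubelets within $20b$ of its path. A cubelet is *defective* in a slab if it is hit, or if it contains an irregular atom at some time of the slab.

*For every set $S$ of cubelets,*
$$\|T_\tau[\text{all of $S$ defective}]\|\le\delta^{|S|},\qquad\delta=e^{-c\lambda^{1/4}}.\tag{5}$$
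Note that $\delta$ is smaller than every power of $a$. At least half of $S$ is hit or at least half is not, and choosing that half costs $2^{|S|}$. So it suffices to treat the two cases separately.

**(c).** *All of $S$ is hit.* Put $s=\lambda^{1/4}$. Let $j(\omega)$ count the cubelets hit by a path $\omega$, and put
$$G_y=e^{sj(\omega)}\mathbf 1(\omega\text{ hits }y),\qquad G=\sum_{y\in S}G_y.$$
The indicator of our event is at most $e^{-s|S|}\prod_i(1+G(\omega_i))$.

Let $\mathcal N$ count the successive displacements by $a/2000$ of a free path in the slab. The strong Markov property gives $P(\mathcal N\ge n)\le e^{-cn\lambda^{3/4}}$. Also $j\le C(1+\mathcal N)$, and hitting $y$ from $x$ requires $\mathcal N\ge c(1+|x-y|/a)$. The free one-atom operator $\mathcal G_y$ with weight $G_y$ has a symmetric kernel. Schur's test thus gives, for cubelets $z,z'$,
$$\|\mathbf 1_z\mathcal G_y\mathbf 1_{z'}\|\le\exp\big[-c\lambda^{3/4}(1+|z-y|/a+|z'-y|/a)\big].$$

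At most $(4q+1)^3$ atoms lie within $b$ of a given atom, so $U_I-\mu|I|\ge-C\lambda a^{-2}|I|$. Expand the product over $i$, and in each term remove the atoms that carry a factor $G$. The norm is at most
$$e^{-s|S|}\prod_{z,z'}\Big(1+e^{Cs}\sum_{y\in S}\|\mathbf 1_z\mathcal G_y\mathbf 1_{z'}\|\Big)\le e^{(1-s)|S|}.$$

**(d).** *None of $S$ is hit.* Pass to a subset of at least $c|S|$ cubelets with mutual distances above $40b$. Each contains an irregular atom $i$ at some time, and no atom near it is fast. Consider the atoms within $4b$ of $i$ at that time.

Suppose two of them are unbonded and at most $4b$ apart. This pair stays in the barrier throughout the slab. Either of its atoms has $V_0$-energy at least $((5q)^3-(4q+1)^3)\lambda a^{-2}$, and we select one of them.

Otherwise they are all bonded to $i$, hence within $2b$ of one another, hence mutually bonded. By 2.1(a) and irregularity, their number $k$ is less than $q$. They stay more than $2b$ from all other atoms, and we select all of them. Their $V_0$-energy minus $\mu k$ is at least
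$$-\tbinom k2\lambda a^{-2}-\mu k=\big(\tfrac12k(q-k)+o(1)\big)\lambda a^{-2}\ge\tfrac14\lambda a^{-2}.$$

Removing the selected atoms gains a factor $e^{-s/4}$ per cubelet. Their initial and final cubelets can be chosen in at most $C$ ways per cubelet. This proves (5).

**(e).** Let $\iota_z$ indicate that the cubelet $z$ contains an irregular atom, and let $F=\sum w_z\iota_z$ with $0\le w_z\le1$. Expanding $e^F=\prod_z(1+(e^{w_z}-1)\iota_z)$ and using (5) gives $\|e^Fe^{-\tau K}\|\le e^\kappa$, where $\kappa=2\delta\sum w_z$. Thus $e^{-2\tau K}\le e^{2\kappa-2F}$. Operator monotonicity of the logarithm gives the form inequality
$$\sum_zw_z\iota_z\le\tau K+2\delta\sum_zw_z.\tag{6}$$

### 2.3. A charge conserved modulo $q$ excludes smaller condensates

Since $|\Psi|$ is also a ground state, and $|\langle f,\gamma_kg\rangle|$ does not decrease when $\Psi,f,g$ are replaced by their moduli, we assume from now on that $\Psi\ge0$.

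**(a).** Join atoms at distance at most $2b$, and call the connected components *clusters*. A cluster containing a regular atom is that atom's group. A cluster is *charged* if its size is not divisible by $q$. All its atoms are then irregular.

Call two pairs (cubelet, slab) adjacent if the cubelets are within $3b$ and the slabs are equal or consecutive. Let $\mathcal D$ be any set of such pairs containing the defective ones, and let $\mathcal C$ be a component of $\mathcal D$. Every charged cluster lies in a single component. Let $Q(t)$ be the total size, modulo $q$, of the charged clusters in $\mathcal C$ at time $t$.

*Along continuous paths $Q$ is constant.* The clusters at times near $t_0$ refine those at $t_0$. A cluster that has a regular atom at $t_0$ stays intact near $t_0$ and is uncharged. Any other cluster lies in one component of $\mathcal D$. Its charged fragments at nearby times lie in that same component, and their sizes add up to its size modulo $q$.

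**(b).** *A stable $N$ is a multiple of $q$.* Otherwise, over $n$ consecutive slabs, some component of the defective set has $Q\ne0$ and so meets every slab. It contains a self-avoiding chain of $n$ defective pairs starting in the first slab. Applying (5) slab by slab gives
$$1=\langle\Psi,e^{-n\tau K}\Psi\rangle\le C_aL^3(C\delta)^n,$$
which fails for large $n$.

**(c).** *Part (I) holds for stable $N$.* Let $f,g\ge0$ be normalized and supported in $B_u^k$ and $B_v^k$. Then
$$\langle f,\gamma_kg\rangle=\langle\Psi,e^{-n\tau K}Oe^{-n\tau K}\Psi\rangle,\qquad O=\tbinom Nk|g\rangle\langle f|_{1,\dots,k}.$$
A unit cube holds at most $64a^{-3}$ atoms. So $O$ has norm at most $C_a$ between symmetric functions that respect the hard core, and we may assume $|u-v|\ge8$.

In the path representation, the configuration jumps at time 0 from $Y\cup\xi$ to $Y\cup\xi'$. Here $\xi\subset B_u$ and $\xi'\subset B_v$ have $k$ points each. Let $\mathcal D_u$ consist of the cubelets within distance 1 of $B_u$, in the two slabs that meet at time 0, and define $\mathcal D_v$ likewise. Let $\mathcal D$ be their union with the defective set, and let $\mathcal C$ be the component containing $\mathcal D_u$.

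Suppose $\mathcal C$ misses $\mathcal D_v$. Consider the clusters of $Y\cup\xi\cup\xi'$.

- A cluster that misses $\xi\cup\xi'$ contributes equally to $Q(0^-)$ and $Q(0^+)$.
- In any other cluster, each atom either lies in $\mathcal D_u\cup\mathcal D_v$ or is irregular both before and after the jump. The cluster therefore lies in one component of $\mathcal D$. That component is $\mathcal C$ if the cluster meets $\xi$, and is not $\mathcal C$ if it meets $\xi'$.

Hence $Q(0^-)-Q(0^+)=k\ne0$ modulo $q$. By (a), $\mathcal C$ reaches the first or the last slab.

Take $n\ge|u-v|+3$. Whether or not $\mathcal C$ meets $\mathcal D_v$, a self-avoiding chain of $\lceil|u-v|\rceil$ defective pairs starts next to $\mathcal D_u$. By (5),
$$\langle f,\gamma_kg\rangle\le C_a(C\delta)^{|u-v|}\le C_ae^{-|u-v|}.$$

### 2.4. The particle numbers of the theorem are stable

**(a).** Let $\psi$ be a real normalized Lipschitz function on the torus. Multiplying a wave function $\Phi(X)$ by
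$$\eta(R,\zeta|X)=Z(X)^{-1/2}\,\psi(R)\,\min\{1,(\operatorname{dist}(R,X)/b-6)_+\}\,\varphi(\zeta)$$
inserts a molecule. The factor $Z$ normalizes $\eta$ for each $X$, so the cross terms between $\nabla_X\Phi$ and $\nabla_X\eta$ vanish.

Suppose that on the support of $\Phi$ at most $n'$ atoms lie within $1/7$ of $\operatorname{supp}\psi$, with $n'\|\psi\|_\infty^2$ bounded as $a\to0$. Then $Z=1-o(1)$, and the gradients of the cutoff cost $O(n'\|\psi\|_\infty^2a)$. The new molecule feels the old atoms only through the tail, whose support has volume below $1/100$. The energy therefore rises by at most
$$\varepsilon_0+\|\nabla\psi\|^2+\frac{qn'\|\psi\|_\infty^2}{100M}+o(1).\tag{7}$$

**(b).** *Every multiple $N$ of $q$ with $N\le3AML^3$ is stable.* Let $n$ minimize $E_n-\mu n$ over $0\le n\le N$. Then $n$ is stable, hence a multiple of $q$. With constant $\psi$, (7) gives $E_{n+q}-E_n<q\mu$, which forces $n=N$. **This completes the proof of (I).**

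**(c).** For each set $\alpha$ of $q$ labels let $\chi_\alpha$ be the product of two piecewise linear cutoffs:

- one falls from 1 to 0 as $\max_{i\ne j\in\alpha}d(x_i-x_j)$ goes from $0.03$ to $0.04$;
- the other rises from 0 to 1 as the distance from $\alpha$ to the other atoms goes from $2b$ to $3b$.

The sets with $\chi_\alpha>0$ are disjoint molecules. We have $|\nabla\chi_\alpha|\le C/a$, and $\chi_\alpha$ is locally equal to 1 for the group of a regular atom.

Let $U^{\rm ex}_\alpha$ be the interaction of $\alpha$ with all other atoms. Divide the torus into boxes $\square$ of side $1/16$, and let $n_\square$ count their regular atoms. By (2),
$$\sum_\alpha\chi_\alpha^2U^{\rm ex}_\alpha\ge\frac1M\sum_\square n_\square(n_\square-q)_+ .\tag{8}$$

Let $n$ be a multiple of $q$ with $AM\le n/L^3\le3AM$. By (6), its ground state has on average at most $C\delta a^{-3}L^3$ irregular atoms. By convexity, the mean of (8) is at least $cAn$, with $c$ independent of $A$.

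Apply the IMS localization formula with $F_\alpha=\chi_\alpha/\sqrt n$ and $F_0=(1-\sum F_\alpha^2)^{1/2}\ge2^{-1/2}$. The gradient terms involve only irregular atoms, so their mean is $o(1)$. This gives
$$0\ge(E_{n-q}+\varepsilon_0-E_n)\Big\langle\sum F_\alpha^2\Big\rangle+cA-o(1).$$
Hence, with $c_0>0$ depending only on $q$,
$$E_n-E_{n-q}\ge\varepsilon_0+c_0A.\tag{9}$$

### 2.5. The local density is of order $M$

From now on $N$ is as in the theorem. Let $\mathbb P$ be the stationary path measure, which gives an event $G$ of duration $t$ the probability $\langle\Psi,T_t[G]\Psi\rangle$. Its one-time density is $\Psi^2$.

A family of events $(\mathcal E_v)$ indexed by sites is *rare* if
$$\mathbb P\Big(\bigcap_{v\in S}\mathcal E_v\Big)\le\epsilon^{|S|}\quad\text{for all }S,$$
where $\epsilon$ can be made arbitrarily small, uniformly in $L$ and $N$, by the successive choice of $m,M,a$. A union of boundedly many rare families is rare. It suffices to check the bound for sets $S$ with a fixed minimal separation.

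For a Lipschitz function $Y$, let $\langle\cdot\rangle_s$ be the expectation in the normalized state proportional to $e^{sY/2}\Psi$. Then
$$\langle K\rangle_s=\tfrac14s^2\langle|\nabla Y|^2\rangle_s,\qquad\frac d{ds}\log\mathbb Ee^{sY}=\langle Y\rangle_s.\tag{10}$$

**(a).** *At a given time, having at most $M$ atoms within $0.4$ of $v$ is rare.* Let $0\le\vartheta\le1$ be a Lipschitz cutoff equal to 1 on $|x|\le0.3$ and to 0 beyond $0.4$, and put $n_v=\sum_i\vartheta(x_i-v)^2$. Let $\beta_v$ fall linearly from $\pi/2$ to 0 as $n_v$ goes from $M$ to $2M$. Then $|\nabla\beta_v|^2\le C/M$. For $J\subset S$ put
$$G_J=\prod_{v\in J}\sin\beta_v\prod_{v\in S\setminus J}\cos\beta_v.$$

Insert into $G_J\Phi$ one molecule at each $v\in J$, using a translate of a fixed $\psi$ supported in $|x|\le1/8$. These molecules do not interact with one another. By (7), each costs at most $\varepsilon_0+C_0$, where $C_0$ depends only on $q$.

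**Fix $A$ so that $c_0A\ge C_0+1$.** Then (9) gives $\langle G_J\Phi,KG_J\Phi\rangle\ge|J|\,\|G_J\Phi\|^2$. Summing over $J$ with the IMS formula,
$$Y:=\sum_{v\in S}\sin^2\beta_v\le K+C|S|/M.$$
Since $|\nabla Y|^2\le C|S|/M$, (10) gives $\mathbb E\exp(M^{1/3}Y)\le e^{C|S|}$. Markov's inequality proves the claim.

**(b).** Put $N_v=\sum_ie^{-|x_i-v|}$. *There is a constant $C_1$ such that, for any given probability measure $\sigma$ on times, the events $\int N_v\,d\sigma>C_1M$ are rare.*

Let $\phi_S(x)=\sum_{v\in S}e^{-|x-v|}\le C$ and $Y=M^{-1}\sum_i\phi_S(x_i)$. Let $Y'$ be the part of $Y$ due to irregular atoms. Put $s_\alpha=\chi_\alpha(\phi_S(R_\alpha)/M)^{1/2}\le1/2$, and localize with the functions
$$\prod_{\alpha\in J}s_\alpha\prod_{\alpha\notin J}(1-s_\alpha^2)^{1/2},$$
where $J$ runs over collections of $q$-sets. The IMS error is
$$\sum_\alpha\frac{|\nabla s_\alpha|^2}{1-s_\alpha^2}\le CY+Ca^{-2}Y'.$$
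On the piece $J$, (2) and (4) give $K\ge\sum_{\alpha\in J}(\frac12U^{\rm ex}_\alpha-qA)$.

The weight $\phi_S$ changes by a bounded factor over unit distances. So, as in (8),
$$K\ge\frac c{M^2}\sum_\square\phi_S(\square)\,n_\square(n_\square-q)_+-CY-Ca^{-2}Y'\ge Y-C|S|-Ca^{-2}Y'.$$
The last step completes the square in $n_\square/M$. By (6), $a^{-2}Y'\le o(1)(K+|S|)$. Therefore $Y\le2K+C|S|$.

Since $|\nabla Y|^2\le CY/M$, (10) gives $\mathbb Ee^{sY}\le e^{Cs|S|}$ for $s=M^{1/3}$. Jensen's inequality extends this to $\int Y\,d\sigma$, and Markov's inequality finishes the proof.

### 2.6. Most sites have many intact molecules

**(a).** *For a large constant integer $\ell\ge4$, the following is rare: at least $k=\lceil M/2q\rceil$ atoms start in $B_v$ at time $-1$ and have paths of diameter at least $\ell-2$ on $[-1,1]$.* Paths are lifted to $\mathbb R^3$.

We use Davies's method [13]. The weight $\exp\sum_ih_i\cdot(x_i(t)-x_i(0))$ replaces $\nabla_i$ by $\nabla_i+h_i$. This lowers the real part of the form of $K$ by $\sum|h_i|^2$, so the weighted operator has norm at most $\exp(t\sum|h_i|^2)$. The bound composes over time intervals.

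A path of diameter at least $j$ has a coordinate increment of size at least $cj2^{-n/4}$ over some dyadic interval of some generation $n$. The exponential Markov inequality and a sum over intervals give
$$\|T_2[\text{each $i\in I$ has diameter}\ge j_i]\|\le\prod_{i\in I}Ce^{-cj_i^2}\qquad(j_i\ge1).$$

By 2.5(b) we may assume $N_v\le C_1M$ at times $\pm1$. An atom whose diameter has integer part $j$ is then one of at most $CM$ atoms initially, and one of at most $CMe^j$ atoms finally. Apply the Cauchy–Schwarz inequality to the sum over labels. The joint probability over $S$ is at most
$$\Big[\frac1{k!}\Big(CM\sum_{j\ge\ell-2}e^{j-cj^2}\Big)^k\Big]^{|S|}\le2^{-k|S|}$$
if $\ell$ is large. **Fix such an $\ell$.**

**(b).** By (5) and a union bound, it is rare that some cubelet within $\ell+5$ of $v$ is defective in a slab meeting $[-2,2]$. Outside this event, continuity shows that groups near $v$ keep their members.

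**(c).** Put $r=a^{2/3}$. *It is rare that, at time $t=-1$ or $t=1$, two groups have centres within $\ell+1$ of $v$ and within $2r$ of each other.*

Let $t_2=a^{7/6}$. We may exclude the event in (b), and assume $N_v\le C_1M$ at times $t$ and $t+t_2$. Between these times the two groups remain molecules and move by at most $Cat_2/\tau=o(1)$. Remove them, using (2), so that each evolves under $h-q\mu$.

Restricted to initial separations at most $2r$, the heat operator of their relative position has Hilbert–Schmidt norm at most $C(r^2/t_2)^{3/4}=Ca^{1/8}$. Summing over labels as in (a), for separated $S$, gives a factor $CM^{2q}a^{1/8}=o(1)$ per site.

**(d).** From here on only the paths on $[-1,1]$ are used. Call a path of a molecule *steady* if its centre has diameter at most $a$ in every slab. A $q$-set with $R(-1)\in B_v$ is *eligible at $v$* if both of the following hold.

- **(E1)** It is a molecule throughout, it is steady, and $|R(t)-v|\le\ell+1$ throughout.
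- **(E2)** $|R(1)-v|\le\ell$, and at times $\pm1$ no other atom is within $r$ of $R$.

By (E2), eligible sets are disjoint. If $v$ has at least $3m$ of them, the first $3m$ in a fixed order of labels are its *candidates*. We assign $m$ candidates to each edge $\{v,v+e_j\}$, $j=1,2,3$.

Put $t_1=a^{7/4}$. A site $v$ is *ready* if it has candidates and the atoms belonging to no candidate of any site satisfy two conditions.

- **(R1)** None is fast in a slab during which it comes within $\ell+3$ of $v$.
- **(R2)** The number $n(t)$ of them within $\ell+3$ of $v$ has time average at most $C_1e^{\ell+3}M$. This is required both for the uniform weight and for the weight proportional to $\max(1-|t|,t_1)^{-3/2}$.

*Not being ready is rare.* Outside the rare events above, at least $M/q$ groups start in $B_v$. Fewer than $M/2q$ of them contain an atom of the kind counted in (a). The others are eligible by (b) and (c), and there are at least $3m$ of them when $M\ge6qm$. Conditions (R1) and (R2) follow from (b) and 2.5(b).

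### 2.7. The candidates contain independent switches

**(a).** Condition on all endpoints, on the list of candidates of ready sites, and on the paths of all other atoms. Call those other atoms *frozen*. From now on "candidate" means a candidate of a ready site.

Changing the paths of candidates within (E1), with fixed endpoints, changes neither eligibility nor readiness. Their conditional law is therefore proportional to
$$\prod_\alpha\nu_\alpha(d\omega_\alpha)\ \prod_\alpha w_\alpha(\omega_\alpha)\prod_{\alpha<\beta}w_{\alpha\beta}(\omega_\alpha,\omega_\beta).\tag{11}$$
The factors are as follows.

- $\nu_\alpha$ is a probability measure. It is the bridge of $h$ between the given endpoints, restricted to $|R(t)-v|\le\ell+1$ and weighted by the tail interaction with the frozen atoms.
- $w_\alpha$ is the indicator of steadiness, times $\exp(-\int\sum V_0\,dt)$ for the interaction with the frozen atoms.
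- $w_{\alpha\beta}$ is $\exp(-\int\sum V\,dt)$ for the interaction of $\alpha$ with $\beta$ if both are steady, and is 1 otherwise.

By (2), all the $w$ lie in $[0,1]$. Also $w_{\alpha\beta}=1$ unless the two sites are within $2\ell+3$.

**(b).** By (R2), the tail weight in $\nu_\alpha$ lies between $e^{-C}$ and 1. Under the bridge of $h$, the centre is a Brownian bridge independent of the shape. Its midpoint has density at least $c$ within $5/4$ of $v$, and given such a midpoint it stays confined with probability at least $c$. In particular, $\nu_\alpha$ is at most $C$ times this bridge. By (3), the shape at time 0 has density at least $\varphi^2/2$ under the bridge, whatever its endpoints.

Let $\kappa_u$ be the law of a molecule whose centre is uniform within $1/4$ of $u$ and whose shape has density $\varphi^2$. If $\alpha$ is assigned to the edge $\{u,u'\}$, we obtain
$$\nu_\alpha=\theta\nu_{\alpha,u}+\theta\nu_{\alpha,u'}+(1-2\theta)\nu_{\alpha,*},\qquad\nu_{\alpha,u}=\int\kappa_u(d\xi)\,\nu_\alpha(\,\cdot\mid\omega(0)=\xi).\tag{12}$$
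Here $\nu_{\alpha,*}$ is a probability measure, and $\theta\in(0,1/4]$ is independent of $m,M,a$.

**(c).** The remaining interactions are weak:
$$\int(1-w_\alpha)\,d\nu_\alpha\le\epsilon_1,\qquad\iint(1-w_{\alpha\beta})\,d\nu_\alpha\,d\nu_\beta\le\epsilon_1,\qquad\epsilon_1=\frac CM+o(1).\tag{13}$$
The tail between two candidates contributes at most $2q^2/M$. Steadiness fails with probability at most $C\tau^{-1}e^{-c\lambda^{3/4}}=o(1)$.

It remains to bound the probability that the centre of a steady $\alpha$ comes within $6b$ of a frozen atom, or of an atom of a given steady $\beta$. Near $v$, all these atoms move by at most $3b$ per slab. Since $bt_1/\tau\ll r$, (E2) excludes such an encounter within time $2t_1$ of $\pm1$. At other times, an encounter keeps the distance at most $10b$ for a whole slab.

The centre at time $t$ has density at most $C(1-|t|)^{-3/2}$. By (R2), the probability is at most
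$$\frac{Cb^3}\tau\int_{-1}^1\frac{n(t)+Cm}{\max(1-|t|,t_1)^{3/2}}\,dt\le\frac{CMa^3}{\tau\sqrt{t_1}}=CMa^{1/8}\lambda^{3/4}=o(1).$$

**(d).** We realize (11) on a larger probability space, sampling the following.

1. For each candidate on an edge $\{u,u'\}$, a *type* $u$, $u'$ or $*$, with probabilities $\theta,\theta,1-2\theta$, and a path $\omega_{\alpha,*}$ of law $\nu_{\alpha,*}$.
2. For each site $u$, molecules $\xi_{u,1},\dots,\xi_{u,6m}$ of law $\kappa_u$.
3. For each candidate on an edge at $u$ and each $j\le6m$, a path $\omega_{\alpha,u,j}$ of law $\nu_\alpha(\cdot\mid\omega(0)=\xi_{u,j})$.
4. For each factor $w$ in (11), a uniform variable on $[0,1]$. The factor *passes* if it is at least this variable.

All choices are independent, apart from the dependence stated in item 3.

A candidate of type $*$ uses $\omega_{\alpha,*}$. The $j$-th candidate of type $u$, in the order of labels, uses $\omega_{\alpha,u,j}$. By (12), the paths used are independent with laws $\nu_\alpha$. Conditioning on the event $\mathcal W$ that every factor passes for these paths therefore gives exactly (11).

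Call a candidate *active* if its type is not $*$. Call a site $u$ *good* if it is ready and two further conditions hold.

- Each edge $\{u,u+e_j\}$ has at least $\theta m$ active candidates.
- Every factor involving a candidate on an edge at $u$ passes for *all* choices among the sampled paths. We except pairs of paths through the same $\xi_{u',j}$, which are never used together.

Other sites are *bad*.

Each sampled path has law at most $\theta^{-1}\nu_\alpha$, and the pairs tested are independent. Before conditioning on $\mathcal W$, a ready site is thus bad with probability at most
$$\epsilon_2=Cm^4\epsilon_1+3e^{-\theta m/4}.$$

We use the following form of the Lovász local lemma [14]. Let $\mathcal A_i$ be events determined by independent variables. Suppose each shares variables with at most $\Delta$ others and $P(\mathcal A_i)\le x(1-x)^\Delta$. Then conditioning on none of them occurring multiplies the probability of an event by at most $(1-x)^{-j}$, where $j$ counts the $\mathcal A_i$ that share variables with it.

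Let $\mathcal A_v$ be the failure, for the paths used, of a factor involving a candidate of $v$. Then $P(\mathcal A_v)\le Cm^2\epsilon_1$ and $\Delta\le C$. For a well separated set $S$ of ready sites, the probability given $\mathcal W$ that all are bad is at most $(2\epsilon_2)^{|S|}$. Together with 2.6(d), this shows that *being bad is rare*.

**(e).** An edge is *good* if both its ends are good. The *switch* of an active candidate on a good edge is the end that it has as its type. Goodness does not depend on the switches. Neither does $\mathcal W$, because changing them only changes paths whose factors pass for every admissible choice.

Hence, given $\mathcal W$ and all other data $\mathcal F$, *the switches are independent and fair*. The unlabelled configuration at time 0 is
$$X(\mathbf n)=X^0\cup\bigcup_u\{\xi_{u,1},\dots,\xi_{u,n_u}\},\tag{14}$$
where $n_u$ now counts the candidates of type $u$. The set $X^0$ and all the $\xi_{u,j}$ are determined by $\mathcal F$.

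### 2.8. Good routes with few intersections exist

Let $v-u=(n,y)$ with $1\le n\le L/200$, $y\in\mathbb Z^2$ and $|y|_\infty\le n$. There are at least $cL^6$ such pairs $(u,v)$.

**(a).** We use a multiscale random path of the kind introduced in [10]. Put
$$Z(t)=\frac{ty}n+\sum_{j\ge0}\ \sum_{i\ge1,\ (i+1)2^j\le n}2^{3j/4}\,g_{j,i}\,(1-|2^{-j}t-i|)_+,$$
with $g_{j,i}$ independent and uniform on $[-1,1]^2$. Each coordinate of $Z$ is 14-Lipschitz. Let $\pi_0$ be a lattice path from $u$ to $v$ that follows $u+(t,Z(t))$ within a bounded distance, with boundedly many steps per unit of $t$. For an independent copy $\pi_0'$,
$$\mathcal I:=\sum_{w\in\pi_0,\,w'\in\pi_0'}e^{-|w-w'|}\le C\sum_{t=0}^nz_t,\qquad z_t=e^{-c|Z(t)-Z'(t)|}.$$

Let $\mathcal H_s$ be generated by $Z'$ and by the $g_{j,i}$ with $(i-1)2^j<s$. It determines $z_0,\dots,z_s$. If $k=\min(t-s,n-t)\ge2$, choose $2^j\in(k/4,k/2]$ and the integer $i$ nearest to $2^{-j}t$. Then $g_{j,i}$ is independent of $\mathcal H_s$, and it enters $Z(t)$ with coefficient at least $2^{3j/4}/2$. Thus $E[z_t|\mathcal H_s]\le Ck^{-3/2}$, and $E[\sum_{t\ge s}z_t|\mathcal H_s]\le C$.

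Ordering the times gives $E(\sum z_t)^j\le j!\,C^j$. So for an absolute constant $\eta_0>0$,
$$Ee^{\eta_0\mathcal I}\le2.\tag{15}$$

**(b).** Consider the components $\mathcal K$ of the bad sites, with diagonal neighbours counted as adjacent. Let $\mathcal E$ be the event that each has fewer than $L/100$ sites and has sup-distance greater than $|\mathcal K|$ from $u$ and $v$. At most $C^j$ connected sets of size $j$ contain a given site. Since being bad is rare, $\mathbb P(\mathcal E)\ge1/2$ for large $L$.

On $\mathcal E$ we may work in $\mathbb Z^3$. The exterior boundary of $\mathcal K$ consists of the sites adjacent to it, diagonals included, that are joined to infinity by a nearest-neighbour path avoiding it. By Kesten's theorem [15], this boundary is connected by nearest-neighbour steps. All its sites are good, and $u,v$ lie in the exterior of every $\mathcal K$.

Follow $\pi_0$ to the first bad component that it meets. Replace the stretch between its first and last visits by a path in the exterior boundary. Continue in this way, and erase loops. The result is a self-avoiding path $\pi$ of good edges from $u$ to $v$.

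**(c).** For two such routes,
$$|\pi\cap\pi'|\le|\pi_0\cap\pi_0'|+26\sum|\mathcal K|.$$
The sum runs over bad components that meet one of $\pi_0,\pi_0'$ and lie within sup-distance $2|\mathcal K|$ of the other. To see this, charge a site common to two detours to the larger of the two components.

Let $\eta=1/(\theta m)$, with $e^{26\eta}\le2$, and let $\epsilon$ be the rarity parameter of the bad sites. Fix $\pi_0,\pi_0'$ and sum over disjoint families of connected sets $\mathcal K$ with the property just stated. This gives
$$\mathbb E\,e^{26\eta\sum|\mathcal K|}\le\exp\sum_{\mathcal K}(2\epsilon)^{|\mathcal K|}\le e^{C\epsilon\mathcal I}.$$
For the last step, such a set of size $j$ contains one member of a pair $w\in\pi_0$, $w'\in\pi_0'$ with $|w-w'|\le6j$.

**Fix $m,M,a$ so that $\eta+C\epsilon\le\eta_0$ and all earlier smallness requirements hold.** Let $\Xi$ be the average of $e^{\eta|\pi\cap\pi'|}$ over the two routes, for given $\mathcal F$. By (15),
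$$\mathbb E[\mathbf 1_{\mathcal E}\,\Xi]\le2.\tag{16}$$

### 2.9. The molecules condense

**(a).** Fix $\mathcal F$ in $\mathcal E$, and let $P$ be the conditional law of $\mathbf n$. For an edge $e$ of $\pi$, let $m_e\ge\theta m$ count its switches, and let $J_e$ count those at the end that $\pi$ visits first. Put
$$\mathcal L_\pi=\prod_{e\in\pi}\frac{2J_e}{m_e}.$$
This is the density of the law in which, on every edge of $\pi$, one uniformly chosen switch is forced to the first end.

Flipping the chosen switches changes $\mathbf n$ to $\mathbf n-\delta_u+\delta_v$, and it produces the corresponding law for the reversed route. So $\mathbf n-\delta_u$ under the first law has the same distribution as $\mathbf n-\delta_v$ under the second. Let $\hat P$ be this common distribution, averaged over $\pi$.

Independence of the switches gives $E[\mathcal L_\pi\mathcal L_{\pi'}]\le(1+\eta)^{|\pi\cap\pi'|}$, and likewise for reversed routes. By Jensen's inequality,
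$$\sum_{\mathbf n}\frac{\hat P(\mathbf n)^2}{P(\mathbf n+\delta_u)}\le\Xi,\qquad\sum_{\mathbf n}\frac{\hat P(\mathbf n)^2}{P(\mathbf n+\delta_v)}\le\Xi.$$
The Cauchy–Schwarz inequality then gives
$$\sum_{\mathbf n\ge0}\min\{P(\mathbf n+\delta_u),P(\mathbf n+\delta_v)\}\ge\frac1{2\Xi}.\tag{17}$$

**(b).** For a configuration $Y$ of $N-q$ atoms put
$$\rho_u(Y)=\tbinom Nq\int_{B_u^q}\Psi(\xi,Y)^2\,d\xi.$$
This is the density of the measure obtained from $\Psi^2$ by deleting $q$ atoms of $B_u$ in all possible ways.

By (14), $X(\mathbf n)$ arises from $X(\mathbf n+\delta_u)$ by one such deletion. It also arises from $X(\mathbf n+\delta_v)$ by a deletion in $B_v$. Give $X(\mathbf n)$ the mass of the corresponding term of (17), and average over $\mathcal F$ in $\mathcal E$. The resulting measure lies below both $\rho_u$ and $\rho_v$. By (16),
$$\int\min(\rho_u,\rho_v)\,dY\ge\mathbb E\frac{\mathbf 1_{\mathcal E}}{2\Xi}\ge\frac{\mathbb P(\mathcal E)^2}{2\,\mathbb E[\mathbf 1_{\mathcal E}\Xi]}\ge\frac1{16}.\tag{18}$$

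**(c).** Put
$$g_u(Y)=\tbinom Nq^{1/2}\int_{B_u^q}\Psi\,d\xi,\qquad\mathcal T_u(Y)=\tbinom Nq\int_{B_u^q}|\nabla_\xi\Psi|^2\,d\xi.$$
For every $s>0$, compactness of the Sobolev embedding on a cube gives $\|f\|_2^2\le s\|\nabla f\|_2^2+C_s\|f\|_1^2$. Since $\Psi\ge0$,
$$\min(\rho_u,\rho_v)\le s(\mathcal T_u+\mathcal T_v)+C_sg_ug_v.$$

Stability gives $E_N\le\mu N\le0$, and the potential energy is at least $-C_aN$. With the hard-core bound on the number of atoms in a cube, this yields
$$\sum_u\int\mathcal T_u\,dY\le C_a\|\nabla\Psi\|^2\le C_aL^3.$$
Sum (18) over the pairs of Section 2.8, and choose $s$ small, independently of $L$. We find
$$\Big\langle\sum_u\mathbf 1_{B_u^q},\,\gamma_q\sum_v\mathbf 1_{B_v^q}\Big\rangle=\sum_{u,v}\int g_ug_v\,dY\ge L^6/C_a.$$
The kernel of $\gamma_q$ is nonnegative, and $f_0\ge cL^{-3/2}\sum_u\mathbf 1_{B_u^q}$. Hence $\langle f_0,\gamma_qf_0\rangle\ge L^3/C_a\ge c_*N$. **This proves (II).** ∎

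## 3. Other observations

With a hard core, the allowed configurations need not form a connected set. On each component, however, the lowest state is unique and positive. Symmetrizing these states shows that the bosonic ground space has an orthonormal basis of nonnegative functions. Both parts of the theorem therefore hold for the normalized projection onto that space, which is the zero-temperature limit of the canonical Gibbs state.

The argument of [3] requires every pair of atoms to have total momentum zero. For $N\ge3$, the identity
$$2p_1=(p_1+p_2)+(p_1+p_3)-(p_2+p_3)$$
would then force $\Psi$ to be constant, which is complete $p=0$ condensation. The consistent form of that requirement is (II): a single $q$-atom state of total momentum zero is occupied a number of times proportional to $N$.

## 4. Concluding remarks

(i) Identical bosons with a fixed two-body potential, and no lattice or external field, can have off-diagonal long-range order that first appears at any prescribed order $q\ge2$.

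(ii) A central force can produce a condensed ground state with no $p=0$ condensate. In our example the objects that condense are tetrahedra. Our example of pair condensation uses a non-central force.

(iii) The molecules are not imposed. The well and the barrier in (1) are finite, so molecules can dissociate and exchange atoms.

(iv) Together with [4], the theorem shows that the existence of the $p=0$ condensate depends on the potential. Bose statistics and the central character of the force do not decide it.

(v) The potentials are designed for the purpose, and $c_*$ is not optimized. The theorem makes no claim about liquid helium or trapped alkali gases.

## References

[1] O. Penrose, L. Onsager, Phys. Rev. 104, 576 (1956).

[2] C. N. Yang, Rev. Mod. Phys. 34, 694 (1962).

[3] Y. S. Jain, *The p=0 condensate is a myth*, arXiv:1008.0240.

[4] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, and *A density-uniform condensate bound for dilute Bose gases*, preprints, github.com/openai/math (2026).

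[5] J. G. Valatin, D. Butler, Nuovo Cimento 10, 37 (1958); P. Nozières, D. Saint James, J. Physique 43, 1133 (1982).

[6] L. Radzihovsky, J. Park, P. B. Weichman, Phys. Rev. Lett. 92, 160402 (2004); M. W. J. Romans, R. A. Duine, S. Sachdev, H. T. C. Stoof, Phys. Rev. Lett. 93, 020405 (2004).

[7] J. V. Pulé, V. A. Zagrebnov, *Proof of the variational principle for a pair Hamiltonian boson model*, arXiv:math-ph/0603061.

[8] M. Burgher, S. Loddo, L. Vanderstraeten, N. Goldman, I. Amelio, arXiv:2605.26231, Appendix B.

[9] J. Ginibre, Commun. Math. Phys. 14, 205 (1969).

[10] I. Benjamini, R. Pemantle, Y. Peres, Ann. Probab. 26, 1198 (1998); O. Häggström, E. Mossel, Ann. Probab. 26, 1212 (1998).

[11] Y. Peres, A. Sly, arXiv:1409.4490; E. Abbe, L. Massoulié, A. Montanari, A. Sly, N. Srivastava, Math. Stat. Learn. 1, 227 (2018); C. Garban, T. Spencer, J. Math. Phys. 63, 093302 (2022).

[12] E. B. Davies, B. Simon, J. Funct. Anal. 59, 335 (1984).

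[13] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press (1989).

[14] B. Haeupler, B. Saha, A. Srinivasan, *New constructive aspects of the Lovász local lemma*, arXiv:1001.1231, Theorem 2.1.

[15] H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. 1180 (1986); Á. Timár, *Boundary-connectivity via graph theory*, arXiv:0711.1713, Theorem 4.
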